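\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newcommand{\Hs}{\mathcal H}
\newcommand{\Vs}{\mathcal V}
\newcommand{\Ps}{\mathcal P}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\adj}{adj}

\begin{document}
\title[Corners and quantum domain walls]{The binormal flow with a corner and the melting of quantum domain walls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive from a microscopic model the self-similar solutions of the binormal flow that start from a corner. The model is the quantum Heisenberg chain with spin $\frac12$ and nearest neighbour interaction, started from a sharp domain wall. For every angle between the two domains other than $0$ and $\pi$, the primitive of the spin converges at scale $\sqrt t$ to the self-similar solution with the same corner. For antiparallel domains the curve folds back on itself and no such solution is available. In this case, which is the usual domain wall problem for the isotropic chain, we prove that the number of spins that cross the wall is asymptotic to $\sqrt{t\log t/2\pi}$, and we find the limit shape of the magnetization. The proof applies the maximum principle to Hilbert space valued Jost solutions.

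\medskip\noindent
{\sc R\'esum\'e.} On montre que les solutions auto-similaires du flot binormal d\'ecrivent la fonte d'une paroi de domaine dans la cha\^ine de Heisenberg quantique. Pour des domaines antiparall\`eles, l'aimantation transport\'ee est \'equivalente \`a $\sqrt{t\log t/2\pi}$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
This article concerns the binormal flow
\begin{equation}\label{BF}
\chi_t=\chi_x\wedge\chi_{xx}
\end{equation}
of an arclength parametrized curve in $\mathbb R^3$, and the equation
\begin{equation}\label{LL}
T_t=T\wedge T_{xx}
\end{equation}
for its tangent $T=\chi_x$. Both are effective equations. The first was introduced by Da Rios \cite{DaR} for thin vortex tubes. The second, known as the Schr\"odinger map or Landau--Lifshitz equation, describes long waves in a Heisenberg ferromagnet \cite{LRT}. Smooth solutions are governed by the cubic Schr\"odinger equation \cite{Ha}, and a theory of weak solutions is due to Jerrard and Smets \cite{JS}.

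The basic rough datum is a corner, that is, a jump of $T$. Its evolution was determined by Guti\'errez, Rivas and Vega; see also Theorems 1.1 and 2.1 in \cite{BV}.

\begin{theorem}[Self-similar solutions \cite{GRV}]\label{GRV}
Let $A^\pm$ be non-collinear unit vectors and define $a>0$ by $e^{-\pi a^2/2}=\frac12|A^++A^-|$. Equation \eqref{BF} has a unique solution $\chi_a(t,x)=\sqrt t\,G(x/\sqrt t)$, smooth for $t>0$, with $\chi_a(0,x)=A^\pm x$ for $\pm x\ge0$. Its curvature is $a/\sqrt t$, and as $s\to\pm\infty$
$$G(s)=A^\pm s+O(1/|s|),\qquad G'(s)=A^\pm+O(1/|s|).$$
\end{theorem}

Banica and Vega \cite{BV} solved the initial value problem for small perturbations of such a corner and continued the solutions through the singular time. They later treated polygonal lines \cite{BV2}. This theory leaves two questions about the corner itself.

The first is whether $\chi_a$ describes the system that the equation approximates. One derives \eqref{BF} and \eqref{LL} by assuming that $T$ varies slowly on the microscopic scale, and a corner violates this assumption. For smooth filaments there are now rigorous derivations, see \cite{dP} and the survey \cite{DMV}, where the extension to corners is raised as an open question for viscous fluids. The second question is what happens in the excluded case $A^+=-A^-$. There $a=\infty$, so the tip, which is at distance $2a\sqrt t$ from the origin, has no limiting position.

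We answer both questions for the Heisenberg ferromagnet. Attach a copy of $\C^2$ to each $m\in\mathbb Z$, with Pauli matrices $\sigma_m=(\sigma_m^1,\sigma_m^2,\sigma_m^3)$, and let
$$H=\sum_{m\in\mathbb Z}(1-P_{m,m+1}),\qquad P_{m,m+1}=\tfrac12(1+\sigma_m\cdot\sigma_{m+1}).$$
The operator $P_{m,m+1}$ exchanges two neighbouring spins. Choose unit vectors $\alpha,\beta\in\C^2$ with $\langle\alpha,\sigma\alpha\rangle=A^-$ and $\langle\beta,\sigma\beta\rangle=A^+$. The domain wall is the state
$$\Omega=\bigotimes_{m\le0}\alpha\otimes\bigotimes_{m\ge1}\beta .$$
A vector is called local if it differs from $\Omega$ on finitely many sites, and $\Hs$ is the completion of the space of local vectors. These are analytic vectors for $H$, so $H$ is essentially self-adjoint on them. It generates the usual infinite volume dynamics. We put $\psi_t=e^{-itH}\Omega$ and $\sigma_m(t)=e^{itH}\sigma_me^{-itH}$. The Heisenberg equation $\partial_t\sigma_m=\sigma_m\wedge(\sigma_{m+1}+\sigma_{m-1})$ is the quantum counterpart of \eqref{LL}. The counterpart of the curve is the family of bounded operators defined by
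\begin{equation}\label{chihat}
\hat\chi_0(t)=\int_0^t\sigma_0(s)\wedge\sigma_1(s)\,ds,\qquad \hat\chi_n(t)-\hat\chi_{n-1}(t)=\sigma_n(t),
\end{equation}
which satisfies $\partial_t\hat\chi_n=\sigma_n\wedge\sigma_{n+1}$.

The rate at which the antiparallel wall $\cdots\uparrow\uparrow\downarrow\downarrow\cdots$ melts has been debated for twenty years. Simulations indicated that the transported magnetization grows like $t^{3/5}$ \cite{GKSS,LZP}. St\'ephan's exact formula for the return probability \cite{St} and the simulations of \cite{MMK} pointed to $t^{1/2}$ instead. Gamayun, Miao and Ilievski \cite{GMI} and Misguich, Pavloff and Pasquier \cite{MPP} compared the chain with \eqref{LL} and its self-similar solutions. The prediction that this classical picture is correct, with a logarithmic enhancement of $t^{1/2}$, comes from these two papers. Tilted walls were also studied in \cite{LZP2}, and Bethe ansatz formulas for domain walls were obtained in \cite{STW}. We know of no earlier proof of the exponent. Rigorous classical limits such as \cite{FKL} require large spin or long range interactions.

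We prove the following two theorems.

\begin{theorem}[Derivation of the self-similar solutions]\label{th1}
Let $A^\pm$ be non-collinear. For every $M>0$ and $j=1,2,3$,
$$\lim_{t\to\infty}\ \frac1{\sqrt t}\,\sup_{|n|\le M\sqrt t}\big\|\big(\hat\chi_n^j(t)-\chi_a^j(t,n)\big)\Omega\big\|=0 .$$
\end{theorem}

\begin{theorem}[The antiparallel wall]\label{th2}
Let $A^-=-A^+=(0,0,1)$. Let $N_n=\sum_{m>n}\frac12(1+\sigma_m^3)$ be the number of up spins to the right of $n$, and let $\E_t$ denote expectation in the state $\psi_t$. Then
$$\lim_{t\to\infty}\ \frac1{\sqrt{t\log t}}\,\sup_{n\in\mathbb Z}\ \E_t\Big|N_n-\frac12\Big(\sqrt{n^2+\tfrac2\pi\,t\log t}-n\Big)\Big|=0 .$$
In particular $\E_tN_0\sim\sqrt{t\log t/2\pi}$.
\end{theorem}

Theorem \ref{th1} is a law of large numbers for all three components of the curve, with no smallness condition on the angle. The antiunitary symmetry $\sigma_m\mapsto-\sigma_m$ reverses time, so the theorem also holds as $t\to-\infty$. The limit is then the self-similar continuation described in \cite{BV}, which is therefore the one selected by the microscopic dynamics.

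Theorem \ref{th2} implies that, in the variable $x=n/\sqrt{t\log t}$, the magnetization $\sigma_n^3$ converges weakly to $-x/\sqrt{x^2+2/\pi}$. The profile equation $G-sG'=2G'\wedge G''$ gives $|\chi_a(t,n)|^2=n^2+4a^2t$. So the limit shape is that of a corner with $e^{-\pi a^2/2}=t^{-1/4}$, which is the relative size of the quantum fluctuations of $\sqrt t$ spins. Note also that the local exponent of $\sqrt{t\log t}$ is $\frac12+\frac1{2\log t}$, which equals $\frac35$ at $t\approx150$. Both theorems concern exact corners and the spin chain. We do not treat the perturbed corners of \cite{BV}, nor the question for fluids.

Here is the idea of the proofs. The solution $\chi_a$ is characterized by two Jost solutions that are bounded and holomorphic in a half-plane, and whose Wronskian has modulus $|\langle\beta,\alpha\rangle|$. The chain also has Jost solutions, which are half-infinite products of $R$-matrices. Applied to $\psi_t$ they give vector valued holomorphic functions, to which the maximum principle applies. Their Wronskian is an operator, equal to $\langle\beta,\alpha\rangle$ up to fluctuations of size $t^{-1/4}$. The main difficulty is to divide by it. We do this in Proposition \ref{dec} by an explicit construction, and deduce an a priori estimate that loses only a power of $t$. Theorem \ref{th1} then follows from Liouville's theorem. In Theorem \ref{th2} the Wronskian consists of the fluctuations alone, and the limit shape comes from an extremal problem for three subharmonic functions.

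The algebraic tools are classical: the Lax pair of \eqref{LL} \cite{Ta}, the Yang--Baxter and Sutherland identities \cite{Fa,Su}, vertex operators \cite{JM}, integrable impurities \cite{AJ}, and fusion \cite{KRS} in its probabilistic form \cite{CP}. We do not use completeness of the Bethe ansatz. The comparison function in \S\ref{s4} plays the role of the $g$-function of \cite{DVZ}, and the passage to subharmonic limits is in the spirit of \cite{ES}.

Section \ref{s2} contains the characterization of $\chi_a$. Theorem \ref{th1} is proved in \S\ref{s3} and Theorem \ref{th2} in \S\ref{s4}. Two algebraic lemmas are proved in the Appendix.

\section{Self-similar solutions of the binormal flow}\label{s2}
Scalar products are antilinear in the first argument. We complete $\alpha$ and $\beta$ to orthonormal bases $(\alpha,\alpha^\perp)$ and $(\beta,\beta^\perp)$, and set
$$\omega=\langle\beta,\alpha\rangle,\qquad \theta_*(z)=i(xz-z^2).$$
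Then $|\omega|=\frac12|A^++A^-|$. In this section $0<|\omega|<1$.

\begin{prop}\label{liouville}
Let $x\in\mathbb R$ and let $u(z)$ be an entire function whose values are row vectors of length two. Suppose that $u\alpha$ and $e^{-\theta_*}u\beta^\perp$ are bounded for $\Im z>0$, and that $u\beta$ and $e^{-\theta_*}u\alpha^\perp$ are bounded for $\Im z<0$. Then
$$iu'(0)=\tfrac12\,u(0)\,(\sigma\cdot G(x)-x).$$
\end{prop}

\begin{proof}
For a unit vector $T$ let $Q_T=\frac12(1-\sigma\cdot T)$, which is an orthogonal projection. With $T=\partial_x\chi_a$ put
$$\mathcal A=izQ_T,\qquad \mathcal B=-\tfrac{iz}2\,\sigma\cdot\partial_t\chi_a-iz^2Q_T .$$
Equation \eqref{LL} gives $\mathcal A_t-\mathcal B_x+[\mathcal A,\mathcal B]=0$ for $t>0$. Since $|\partial_t\chi_a|=a/\sqrt t$ is integrable at $0$, the equation $\partial_tf=\mathcal B(t,x)f$ has a propagator $\mathcal W(x)$ from $t=0$ to $t=1$. Define
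$$U_*(x,z)=\mathcal W(x)\exp(izxQ_{A^\pm}),\qquad \pm x\ge0 .$$
This matrix is entire in $z$, and
$$\det U_*=e^{\theta_*},\qquad U_*(x,0)=I,\qquad i\partial_zU_*(x,0)=\tfrac12(\sigma\cdot G(x)-x).$$
Using the zero curvature equation on $[t_0,1]\times[0,x]$ and letting $t_0\to0$, we get $\partial_xU_*=\mathcal A(1,x)U_*$.

As $x\to\pm\infty$, the functions $\mathcal B(\cdot,x)$ are dominated by a fixed integrable function, and by Theorem \ref{GRV} their primitives tend to $-iz^2tQ_{A^\pm}$. Hence $\mathcal W(x)\to\exp(-iz^2Q_{A^\pm})$.

Let $\Im z\ge0$. Then $|U_*\alpha|$ is nonincreasing in $x$ and tends to $1$ at $-\infty$, while $|e^{-\theta_*}U_*\beta^\perp|$ is nondecreasing and tends to $1$ at $+\infty$. Let $D$ be the matrix with columns $\alpha$ and $e^{-\theta_*}\beta^\perp$. We have shown that $U_*D$ is bounded, and $|\det U_*D|=|\omega|$. So $uU_*^{-1}=(uD)(U_*D)^{-1}$ is bounded in the upper half-plane. The same argument with $\beta$ and $\alpha^\perp$ applies in the lower half-plane. By Liouville's theorem $u=u(0)U_*$.
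\end{proof}

\section{Proof of Theorem \ref{th1}}\label{s3}
In \S\S\ref{s31}--\ref{s34} the vectors $\alpha,\beta$ are arbitrary. By the antiparallel case we mean $\alpha=(1,0)$, $\beta=(0,1)$. The spectral parameter is $\zeta$, and we always write $y=\Re\zeta$.

\subsection{The Jost solutions of the chain}\label{s31}
We add an auxiliary spin with Pauli matrices $\sigma$ and put $\Vs=\C^2\otimes\Hs$. Operators on $\Vs$ are $2\times2$ matrices whose entries act on $\Hs$. Likewise operators $\Hs\to\Vs$ are columns and operators $\Vs\to\Hs$ are rows. Let $P_m=\frac12(1+\sigma\cdot\sigma_m)$ exchange the auxiliary spin and the spin at $m$, and let
$$R_m(\zeta)=\frac{\zeta+P_m}{\zeta+1},\qquad R_m(\zeta)^{-1}=R_m(-\zeta).$$
This operator is a contraction for $y\ge0$ and is unitary for $y=0$. It acts trivially when the two spins are in the same state. For $y\ge0$ define a column and a row by
$$\ell_n(\zeta)=\lim_{L\to\infty}R_nR_{n-1}\cdots R_{-L}|\alpha\rangle,\qquad r_n(\zeta)=\lim_{L\to\infty}\langle\beta|R_L\cdots R_{n+2}R_{n+1}.$$
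On a local vector the first sequence is eventually constant. For the second it suffices to follow an auxiliary spin $\beta^\perp$ across sites in the state $\beta$. It is deposited at the $j$-th site with amplitude $\zeta^{j-1}(\zeta+1)^{-j}$, and
\begin{equation}\label{one}
\sum_{j\ge1}\big|\zeta^{j-1}(\zeta+1)^{-j}\big|^2=\frac1{2y+1}.
\end{equation}
The adjoint sequences are of the same two kinds. So the limits exist strongly, together with their adjoints. They are contractions, holomorphic for $y>0$, and Cauchy's estimate gives
\begin{equation}\label{lip}
\|\partial_\zeta\ell_n\|\le1/y,\qquad\|\partial_\zeta r_n\|\le1/y .
\end{equation}

To a column $\ell$ with entries $\ell^1,\ell^2$ we associate the row $\tilde\ell=(\ell^2,-\ell^1)$. To a row $r=(r^1,r^2)$ we associate the column $\tilde r$ with entries $r^2,-r^1$. If the entries of $\ell$ commute with those of $r$, Cramer's rule holds:
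\begin{equation}\label{cramer}
\ell r+\tilde r\tilde\ell=I\otimes r\ell .
\end{equation}
This applies to $\ell_n(\zeta')$ and $r_n(\zeta)$, whose entries act on disjoint sets of sites.

Fix $t>0$ and $n\in\mathbb Z$. For $|\zeta|>1$ set
\begin{gather*}
V(\zeta)=\frac{P_0+P_1-P_{0,1}-1-\zeta[P_0,P_{0,1}]}{\zeta^2-1},\qquad \theta(\zeta)=\frac{it}{\zeta(\zeta-1)}+n\log\Big(1-\frac1\zeta\Big),\\
U(\zeta)=U_n(\zeta)=R_n\cdots R_1\,e^{-it(H+V(\zeta))}.
\end{gather*}
For $n<0$ the product $R_n\cdots R_1$ means $R_{n+1}^{-1}\cdots R_0^{-1}$. The operator $U$ is holomorphic in $|\zeta|>1$, including $\zeta=\infty$, and unitary for $y=0$. Since $i[P_0,P_{0,1}]=\frac12\sigma\cdot(\sigma_0\wedge\sigma_1)$, Duhamel's formula gives, for fixed $t,n$ and $\zeta\to\infty$,
\begin{equation}\label{sym}
U(\zeta)=e^{-itH}\Big(1+\frac1{2\zeta}\big(\sigma\cdot\hat\chi_n(t)-n\big)+O(|\zeta|^{-2})\Big).
\end{equation}
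We shall use the reflection $m\mapsto1-m$. It exchanges $\alpha$ and $\beta$, and it turns $\ell_n(\zeta)$, $V(\zeta)$, $U_n(\zeta)$ into $r_{-n}(\bar\zeta)^*$, $V(-\zeta)=V(\bar\zeta)^*$, $U_{-n}(-\zeta)$.

The next two lemmas are proved in the Appendix.

\begin{lemma}\label{inter}
For $y\ge0$ and $|\zeta|>1$,
\begin{equation}\label{I1}
U(\zeta)\ell_0(\zeta)=\ell_n(\zeta)e^{-itH},\qquad r_n(\zeta)U(\zeta)=e^{-itH}r_0(\zeta).
\end{equation}
For $y>1$,
\begin{equation}\label{I2}
U(\zeta)\tilde r_0(\zeta-1)=e^{\theta}\tilde r_n(\zeta-1)e^{-itH},\qquad \tilde\ell_n(\zeta-1)U(\zeta)=e^{\theta}e^{-itH}\tilde\ell_0(\zeta-1).
\end{equation}
\end{lemma}

\begin{lemma}\label{comm}
If each of $b,b'$ is an entry of $\ell_n$ or of $r_n$, then $\|[b(\zeta),b'(\zeta')^*]\|\le2/y$ for $y>0$ and $\Re\zeta'\ge0$.
\end{lemma}

The main objects of the proof are the $\Vs$-valued functions
$$X(\zeta)=U(\zeta)(\alpha\otimes\Omega),\qquad Y(\zeta)=U(\zeta)(\beta\otimes\Omega),\qquad Z(\zeta)=\tilde r_n(\zeta)\psi_t .$$
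We have $\|Z\|\le\sqrt2$. Since $\ell_0\Omega=\alpha\otimes\Omega$, the first identity in \eqref{I1} and its reflection give
\begin{equation}\label{XY}
X(\zeta)=\ell_n(\zeta)\psi_t\quad(y\ge0),\qquad Y(\zeta)=r_n(-\bar\zeta)^*\psi_t\quad(y\le0).
\end{equation}
So $\|X\|\le1$ for $y\ge0$ and $\|Y\|\le1$ for $y\le0$. Our task is to control $Y$ for $y>0$.

For $y\ge3$ let $d(\zeta)=r_n(\zeta)\ell_n(\zeta-1)$ and $X^\flat(\zeta)=X(\zeta-1)$. By \eqref{lip}, $\|X^\flat-X\|\le2/y$. We have $r_0(\beta\otimes\Omega)=\Omega$ and $\tilde\ell_0(\beta\otimes\Omega)=\gamma\Omega$, where $\gamma=\alpha_2\beta_1-\alpha_1\beta_2$. Hence \eqref{cramer} and Lemma \ref{inter} yield
\begin{equation}\label{key}
d(\zeta)Y(\zeta)=X^\flat(\zeta)+\gamma e^{\theta(\zeta)}Z(\zeta).
\end{equation}
The operator $d$ is the Wronskian mentioned in the Introduction.

\begin{lemma}\label{fluct}
If $y\ge3$, $\Re\zeta'=0$ and $|\zeta'|>1$, then $\|(d(\zeta)-\omega)Y(\zeta')\|\le Cy^{-1/2}$.
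\end{lemma}

\begin{proof}
By \eqref{XY} and Lemma \ref{comm}, the left side is at most $\|(d(\zeta)-\omega)\psi_t\|+C/y$. By \eqref{lip} we may replace $d(\zeta)$ with $r_n(\zeta)\ell_n(\zeta)$ at the cost of $C/y$. By \eqref{I1},
$$r_n\ell_n\psi_t=r_nU\ell_0\Omega=e^{-itH}r_0(\alpha\otimes\Omega).$$
Now write $\alpha=\omega\beta+\langle\beta^\perp,\alpha\rangle\beta^\perp$ and use \eqref{one}.
\end{proof}

\subsection{A decomposition of the initial state}
By Lemma \ref{inter} we control $U$ on the ranges of $\ell_0(\zeta)$ and $\tilde r_0(\zeta-1)$. We shall split $\beta\otimes\Omega$ into two holomorphic pieces which belong to these ranges on opposite edges of the strip
$$\Sigma_m=\{m+\tfrac12\le2y\le m+\tfrac32\}.$$
Put $B(m)=\sqrt{m\log m}$ in the antiparallel case and $B(m)=m^{3/2}$ otherwise.

\begin{prop}\label{dec}
For each integer $m\ge2$ there are $\Vs$-valued functions $\Phi_1,\Phi_2$, bounded and holomorphic near $\Sigma_m$, such that $\Phi_1+\Phi_2=\beta\otimes\Omega$ and
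$$\Phi_1(\zeta)=\ell_0(\zeta)\varphi_1(\zeta)\ \text{ if }2y=m+\tfrac12,\qquad \Phi_2(\zeta)=\tilde r_0(\zeta-1)\varphi_2(\zeta)\ \text{ if }2y=m+\tfrac32,$$
with $\|\varphi_1\|+\|\varphi_2\|\le CB(m)$.
\end{prop}

We first describe a family of vectors on one half-chain, whose sites we list starting from the wall. Write $|0\rangle,|1\rangle$ for $\alpha,\alpha^\perp$ on the left and for $\beta,\beta^\perp$ on the right, and call $|1\rangle$ a particle. If $e$ is a vector on the half-chain, $|i\rangle e$ is obtained by shifting $e$ one step away from the wall and putting the first site in the state $|i\rangle$. Let $e_0$ be the state without particles. For $2\Re W>j\ge1$ define $e_j=e_j(W)$ by
\begin{equation}\label{rec}
e_j=\Big(1-\frac jW\Big)|0\rangle e_j+\frac jW\,|1\rangle e_{j-1}.
\end{equation}
Since $|1-j/W|<1$, there is a unique solution. It has $j$ particles, it is holomorphic in $W$, and
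\begin{equation}\label{norm}
\|e_j(W)\|^2=\prod_{l=1}^j\frac{l}{2\Re W-l}.
\end{equation}

\begin{lemma}\label{strings}
Let $2\Re W>j$ and $i\in\{0,1\}$. On the right half-chain,
\begin{equation}\label{SR}
r_0(W)\big(|i\rangle\otimes e_j(W)\big)=e_{i+j}(W+1).
\end{equation}
On the left half-chain, for $y\ge0$ and $K=W+\zeta$,
\begin{equation}\label{SL}
\ell_0(\zeta)e_j(W)=\Big(1-\frac jK\Big)|0\rangle\otimes e_j(W)+\frac jK\,|1\rangle\otimes e_{j-1}(W).
\end{equation}
\end{lemma}

\begin{proof}
Let $F_{i,j}$ be the left side of \eqref{SR}. It has $i+j$ particles. We use \eqref{rec} and $r_0=r_1R_1$. The operator $R_1(W)$ exchanges the two spins with amplitude $1/(W+1)$ and keeps them with amplitude $W/(W+1)$. So $F_{i,j}$ is a combination of vectors $|1\rangle F_{i',j'}$ with $i'+j'=i+j-1$, whose coefficients add up to $\frac{i+j}{W+1}$, and of vectors $|0\rangle F_{i',j'}$ with $i'+j'=i+j$, whose coefficients add up to $1-\frac{i+j}{W+1}$. By induction on the position of its last particle, every configuration has the same coefficient in $F_{i,j}$ as in $e_{i+j}(W+1)$.

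Let $F_j$ be the right side of \eqref{SL}. By \eqref{rec} and $\ell_0=R_0\ell_{-1}$, the vectors $L_j=\ell_0e_j$ satisfy
$$L_j=R_0\Big[\Big(1-\frac jW\Big)|0\rangle L_j+\frac jW|1\rangle L_{j-1}\Big].$$
As $R_0$ is a contraction, this determines them from $L_0=F_0$. So it suffices to check the same relation for $F_j$. Insert $F_j,F_{j-1}$ in the bracket and multiply by $WK$. The components with (first site, auxiliary spin) equal to $(0,0)$, $(0,1)$, $(1,0)$, $(1,1)$ are
$$(W-j)(K-j)e_j,\quad j(W-j)e_{j-1},\quad j(K-j+1)e_{j-1},\quad j(j-1)e_{j-2}.$$
The middle coefficients differ by $j(\zeta+1)$, so $R_0$ changes them into $j(W-j+1)$ and $j(K-j)$. The outer ones are unchanged. By \eqref{rec} these are the components of $WKF_j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dec}]
Let $\Ps_k$ be the space of homogeneous polynomials of degree $k$ in two variables. We declare the monomials orthogonal, with $\|p_1^{k-j}p_2^j\|^2=\binom kj^{-1}$. This norm is invariant under unitary changes of variables. A vector $v\in\C^2$ is identified with the form $v(p)=v_1p_1+v_2p_2$. We use the variable $p$ for the left half-chain, $q$ for the right one, and $s$ for the auxiliary spin. For $2\Re W>k$, define linear maps from $\Ps_k$ to the left and right half-chains by
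$$S^-_W\big(\alpha(p)^{k-j}\alpha^\perp(p)^j\big)=e_j(W),\qquad S^+_W\big(\beta(q)^{k-j}\beta^\perp(q)^j\big)=e_j(W).$$
Lemma \ref{strings} implies that, for $f\in\Ps_k$,
\begin{equation}\label{poly}
\ell_0(\zeta)S^-_{k-\zeta}f=S^-_{k-\zeta}\frac{s\cdot\nabla_pf}{k},\qquad \tilde r_0(\zeta-1)S^+_{\zeta-1}f=S^+_\zeta\big((s_1q_2-s_2q_1)f\big).
\end{equation}

Suppose that $f_1\in\Ps_{m+1}\otimes\Ps_m$ and $f_2\in\Ps_m\otimes\Ps_{m-1}$, in the variables $(p,q)$, solve
\begin{equation}\label{bez}
\beta(s)\alpha(p)^m\beta(q)^m=g_1+g_2,\qquad g_1=\frac{s\cdot\nabla_pf_1}{m+1},\quad g_2=(s_1q_2-s_2q_1)f_2 .
\end{equation}
With $W=m+1-\zeta$ we set
$$\Phi_j=(S^-_W\otimes S^+_\zeta)g_j,\qquad \varphi_1=(S^-_W\otimes S^+_\zeta)f_1,\qquad\varphi_2=(S^-_W\otimes S^+_{\zeta-1})f_2 .$$
Each $g_j$ has degree $m$ in $p$ and in $q$. On $\Sigma_m$ both $2\Re W$ and $2y$ are at least $m+\frac12$. So by \eqref{norm} the $\Phi_j$ are bounded and holomorphic near $\Sigma_m$, and their sum is $\beta\otimes\Omega$.

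We use $\varphi_1$ only on the left edge and $\varphi_2$ only on the right edge. There each of the four maps involved acts on some $\Ps_k$ with a parameter $W'$ such that $2\Re W'=k+\frac12$. For such a parameter and $j\le k$, \eqref{norm} gives
\begin{equation}\label{ratio}
\binom kj\|e_j(W')\|^2=\prod_{l=k+1-j}^k\frac l{l-\frac12}\le2\sqrt{\frac{k+1}{k+1-j}},
\end{equation}
because $l^2/(l-\frac12)^2\le l/(l-1)$ for $l\ge2$. The required identities follow from \eqref{poly}, and $\|\varphi_j\|\le C\sqrt m\,\|f_j\|$.

It remains to solve \eqref{bez}. Consider $E=q\cdot\nabla_p:\Ps_{m+1}\otimes\Ps_m\to\Ps_m\otimes\Ps_{m+1}$. On both spaces our norm is the same multiple of the Bargmann norm, for which $E^*=p\cdot\nabla_q$. On the first space $E^*E-EE^*=p\cdot\nabla_p-q\cdot\nabla_q=1$. Hence $\|Ef\|\ge\|f\|$, and $E$ is bijective because the dimensions agree. Let
$$f_1=(m+1)E^{-1}\big(\alpha(p)^m\beta(q)^{m+1}\big).$$
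Then $\beta(s)\alpha(p)^m\beta(q)^m-g_1$ is linear in $s$ and vanishes at $s=q$, so it has the form $g_2$. We have $\|g_1\|=\|f_1\|\le m+1$ and $\|g_2\|^2=\frac{m+1}m\|f_2\|^2$, so $\|f_2\|\le m+2$. This gives the bound $Cm^{3/2}$.

In the antiparallel case put
$$f^{(m)}=\frac{(p_1q_2)^{m+1}-(p_1q_2-p_2q_1)^{m+1}}{q_1}=\sum_{j=0}^m(-1)^j\binom{m+1}{j+1}p_1^{m-j}p_2^{j+1}q_1^jq_2^{m-j}.$$
Differentiating the first expression shows that $f_1=f^{(m)}$ and $f_2=-f^{(m-1)}$ solve \eqref{bez}. The terms of $\varphi_1$ have different numbers of particles, so \eqref{ratio} gives
$$\|\varphi_1\|^2\le\sum_{j=0}^m\frac{m+1}{j+1}\cdot\frac{4(m+2)}{m+1-j}=8(m+1)\sum_{j=1}^{m+1}\frac1j .$$
The same estimate holds for $\varphi_2$, with $m-1$ in place of $m$.
\end{proof}

\subsection{The a priori estimate}

\begin{prop}\label{apriori}
Suppose $y\ge4$, $t\le|\zeta|^3$ and $|n|\le|\zeta|^2$. For every unit vector $\xi\in\Vs$,
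$$|\langle\xi,Y(\zeta)\rangle|\le CB(y)\Big[\|\ell_n(\zeta)^*\xi\|+\frac1y+|e^{\theta(\zeta)}|\Big(\|\tilde r_n(\zeta)^*\xi\|+\frac1y\Big)\Big].$$
In particular $\|Y(\zeta)\|\le Cy^{3/2}(1+|e^{\theta(\zeta)}|)$.
\end{prop}

\begin{proof}
The strips $\Sigma_m$ with $m=\lfloor2y\rfloor-2$ and $m=\lfloor2y\rfloor+1$ lie on either side of $\zeta$, and $\frac14\le|\Re\zeta'-y|\le\frac54$ on them. For fixed $t,n$ the function $U$ is bounded in $\Re\zeta'\ge2$. So $2\pi iY(\zeta)$ is the difference of the integrals of
$$Y(\zeta')\,\frac{e^{-(\zeta'-\zeta)^4}}{\zeta'-\zeta}$$
along the central lines of the two strips. In each strip write $Y=U\Phi_1+U\Phi_2$. Move the integral of the first term to the left edge, and that of the second to the right edge. On these edges Lemma \ref{inter} gives
$$U\Phi_1=\ell_n(\zeta')e^{-itH}\varphi_1,\qquad U\Phi_2=e^{\theta(\zeta')}\tilde r_n(\zeta'-1)e^{-itH}\varphi_2 .$$
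By \eqref{lip}, the operators $\ell_n(\zeta')$ and $\tilde r_n(\zeta'-1)$ differ from $\ell_n(\zeta)$ and $\tilde r_n(\zeta)$ by at most $C(1+|\zeta'-\zeta|)/y$. Moreover
$$|\theta(\zeta')-\theta(\zeta)|\le C(1+|\zeta'-\zeta|^3).$$
Indeed $|\theta'|\le C$ in the disc $|\zeta'-\zeta|\le|\zeta|/2$, and outside it we use $|\theta|\le C(t+|n|)\le C|\zeta|^3$. The kernel is $O(e^{-|\zeta'-\zeta|^4/2})$ on the strips. We take the scalar product with $\xi$, use $\|\varphi_j\|\le CB(y)$, and integrate.
\end{proof}

\subsection{Estimates in self-similar variables}\label{s34}
Let $\Lambda=1$ for Theorem \ref{th1} and $\Lambda=\frac14\log t$ for Theorem \ref{th2}. From now on $t\to\infty$ along a sequence, and $n=n(t)$ satisfies
\begin{equation}\label{scal}
n/\sqrt{t\Lambda}\to x\in\mathbb R .
\end{equation}
We regard $X,X^\flat,Y,Z,\theta$ as functions of $z$, where
$$\zeta=\frac iz\sqrt{\frac t\Lambda},\qquad y=\frac{\Im z}{|z|^2}\sqrt{\frac t\Lambda}.$$
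Then $\theta/\Lambda\to\theta_*$ locally uniformly in $z\in\C$.

\begin{prop}\label{near}
For each $M\ge1$ there is $C_M$ such that, for large $t$ and $|z|\le M$,
\begin{align}
\|Y(z)\|&\le t^{C_M\Im z}&&\text{if }\Im z\ge0,\label{N1}\\
\|X^\flat(z)+\gamma e^{\theta}Z(z)-\omega Y(z)\|&\le t^{-\frac14+C_M\Im z+o(1)}&&\text{if }\Im z\ge1/\log t.\label{N2}
\end{align}
The term $o(1)$ is uniform in $z$.
\end{prop}

\begin{proof}
We claim that $\|Y\|\le t^{C}$ on the upper semicircle $|z|=2M$, with $C$ depending on $M$. Where $y\ge4$ this follows from Proposition \ref{apriori}, since $|\theta|\le C\Lambda$. Where $0\le y\le4$, the operators $V(\zeta)$ and $R_m(\zeta)^{\pm1}$ differ by $O(|\zeta|^{-2})$ from their values at $i\Im\zeta$, which are self-adjoint and unitary respectively. So there
$$\|U(\zeta)\|\le\exp\big(C(t+|n|)|\zeta|^{-2}\big)\le e^{C\Lambda}.$$

The logarithm of the norm of a holomorphic function is subharmonic. In the half-disc of radius $2M$, the harmonic measure of the semicircle at a point $|z|\le M$ is at most $C\Im z$. Since $\|Y\|=1$ on the real axis, we get \eqref{N1}. Now fix $z$ as in \eqref{N2}, so that $y=t^{1/2+o(1)}$. We apply the same argument to $z'\mapsto(d(\zeta)-\omega)Y(z')$, which by Lemma \ref{fluct} is $O(y^{-1/2})$ on the real axis. Taking $z'=z$ and using \eqref{key} gives \eqref{N2}.
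\end{proof}

\subsection{Identification of the limit}
Now $0<|\omega|<1$ and $\Lambda=1$. The function $Y$ is bounded, uniformly in $t$, on the set $\{|z|\le M,\ \Im z\le1/(8C_M)\}$. This follows from \eqref{XY} for $\Im z\le0$, from \eqref{N1} for $0\le\Im z\le1/\log t$, and from \eqref{N2} in the remaining region. By reflection, $X$ is locally uniformly bounded in a neighbourhood of the closed upper half-plane.

Let $\xi_t\in\Vs$ be arbitrary unit vectors. As $\alpha,\beta$ span $\C^2$, Montel's theorem gives a subsequence along which
$$u(z)v=\lim\,\langle\xi_t,U(z)(v\otimes\Omega)\rangle,\qquad v\in\C^2,$$
exists locally uniformly in a complex neighbourhood of the real axis. We may assume that $u\alpha$ is also defined by this limit in the upper half-plane and $u\beta$ in the lower one. Both are bounded by $1$ there. We may also assume that $\langle\xi_t,Z\rangle$ converges to a bounded holomorphic function $\kappa$ on $\Im z>0$.

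By \eqref{N2}, just above the real axis we have
$$\omega\,u\beta=u\alpha+\gamma e^{\theta_*}\kappa .$$
This formula extends $u\beta$ to an entire function. Since $\alpha-\omega\beta$ is a nonzero multiple of $\beta^\perp$, it also shows that $e^{-\theta_*}u\beta^\perp$ is bounded for $\Im z>0$. The reflection changes $(x,z)$ into $(-x,-z)$ and preserves $\theta_*$. So in the same way $u\alpha$ is entire and $e^{-\theta_*}u\alpha^\perp$ is bounded for $\Im z<0$.

Thus Proposition \ref{liouville} applies. Derivatives at $z=0$ converge, so by \eqref{sym} its conclusion reads
$$\big\langle\xi_t,\ e^{-itH}\sigma\cdot\big(t^{-1/2}\hat\chi_n(t)-G(x)\big)(v\otimes\Omega)\big\rangle\to0 .$$
Since the sequence of times and the vectors $\xi_t$ were arbitrary, the vector on the right tends to $0$ in norm. Summing its squared norm over an orthonormal basis of vectors $v$, we obtain
$$\sum_{j=1}^3\big\|\big(t^{-1/2}\hat\chi^j_n(t)-G^j(x)\big)\Omega\big\|^2\to0 .$$
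This holds along every sequence satisfying \eqref{scal}, which proves Theorem \ref{th1}.\qed

\section{Proof of Theorem \ref{th2}}\label{s4}
Now $\omega=0$, $\gamma=-1$ and $e^{-\Lambda}=t^{-1/4}$. We keep the assumption \eqref{scal}. For fixed $z$ in the upper half-plane $\C_+$ we have $y=e^{2\Lambda+o(\Lambda)}$. Put
$$\rho=\sqrt{2/\pi},\qquad \mu(x)=\sqrt{x^2/4+\rho^2}-x/2 .$$
We have to show that $N_n/\sqrt{t\Lambda}$ tends to $\mu(x)$ in mean.

The commutator $i[H,N_0]=-\frac12(\sigma_0\wedge\sigma_1)^3$ is bounded, and $N_0\Omega=0$. So $\psi_t$ lies in the domain of $N_0$, and \eqref{chihat} gives
\begin{equation}\label{count}
e^{-itH}\hat\chi^3_n(t)\Omega=-(n+2N_n)\psi_t .
\end{equation}

\subsection{An extremal problem}
Let $z_0=x/2+i\rho$, and let $\Gamma_3$ be the open vertical ray from $z_0$ to infinity. Define
$$\phi(z)=\tfrac12\Re\theta_*(z)=(\Re z-x/2)\Im z,\qquad w(z)=\Im\int_0^{z-x/2}\sqrt{s^2+\rho^2}\,ds,$$
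where the root is positive for real $s$ and is cut along the two rays $\pm i[\rho,\infty)$. The function $w$ is harmonic in $\C_+\setminus\overline{\Gamma_3}$ and near $\mathbb R$, and it vanishes on $\mathbb R$. It is continuous, and symmetric about the line $\Re z=x/2$. Along this line it increases from $0$ to $\pi\rho^2/4=\frac12$, which it reaches at $z_0$, and it equals $\frac12$ on $\Gamma_3$. It increases as one leaves $\Gamma_3$ horizontally. The explicit primitive shows that $w-|\phi|$ is bounded in $\C_+$. Writing $\partial_\eta$ for the derivative with respect to $\Im z$, we have
\begin{equation}\label{der}
\partial_\eta(w+\phi)(0)=\mu(x),\qquad\partial_\eta(w-\phi)(0)=\mu(x)+x .
\end{equation}

For a sequence $F$ of holomorphic functions such that $\Lambda^{-1}\log\|F\|$ is locally uniformly bounded above in $\C_+$, let $v[F]$ be the upper semicontinuous regularization of $\limsup\Lambda^{-1}\log\|F\|$. It is subharmonic or identically $-\infty$ \cite[Theorem 3.4.3]{Ra}. Consider
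$$v_1=v[e^{-\theta/2}X^\flat],\qquad v_2=v[e^{\theta/2}Z],\qquad v_3=v[e^{-\theta/2}X^\flat-e^{\theta/2}Z].$$
The bounds on $X^\flat$ and $Z$ and the triangle inequality give
\begin{equation}\label{trop}
v_1\le-\phi,\qquad v_2\le\phi,\qquad v_j\le\max_{k\ne j}v_k\quad(j=1,2,3).
\end{equation}
By \eqref{N2}, the upper limit of $v_3$ at each real point is at most $-1$.

\begin{prop}\label{extremal}
We have $v_1\le-w$ on $\C_+\cap\{w<\frac12\}$, and $\max(v_1,v_2)\le-\frac12$ on $\Gamma_3$.
\end{prop}

\begin{proof}
Let $w_1=-w$ where $\phi\ge0$, and $w_1=\max(-w,w-1)$ where $\phi\le0$. The two formulas agree on the line $\Re z=x/2$. Let $w_2$ be the reflection of $w_1$ in this line, and let $w_3=w-1$. Set
$$\Gamma_1=\{w=\tfrac12,\ \phi<0\},\qquad\Gamma_2=\{w=\tfrac12,\ \phi>0\}.$$
The sets $\Gamma_1,\Gamma_2,\Gamma_3$ are disjoint, and $w_1=w_2=w_3=-\frac12$ on each of them. The function $w_j$ is harmonic near each point of $\C_+\setminus(\Gamma_j\cup\{z_0\})$. For $w_1$ near a point of $\Gamma_3$, this holds because $w_1+\frac12$ is the odd reflection of $\frac12-w$. The same applies to $w_2$.

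Let $e=\max_j(v_j-w_j)$. At a point of $\Gamma_j$, the last inequality in \eqref{trop} shows that the maximum is attained by an index $k\neq j$. So at every point other than $z_0$ it is attained by a function $v_k-w_k$ that is subharmonic near that point. Therefore $e$ is subharmonic in $\C_+\setminus\{z_0\}$. It is bounded above, by \eqref{trop} and the boundedness of $w-|\phi|$. Its upper limit at each real point is at most $0$. The extended maximum principle \cite[Theorem 3.6.9]{Ra}, with exceptional points $z_0$ and $\infty$, gives $e\le0$ in $\C_+\setminus\{z_0\}$.
\end{proof}

We pass from such bounds to derivatives at the origin as follows.

\begin{lemma}\label{hopf}
Let $u_t$ be subharmonic near the half-disc $\{|z|\le\delta,\ \Im z\ge0\}$ and uniformly bounded above on it. Assume that $u_t\le0$ on the diameter, that $u_t(0)=0$, and that $u_t$ is differentiable at $0$. Let $g$ be harmonic near the half-disc and zero on the diameter. If $\limsup u_t\le g$ on the open semicircle, then $\limsup\partial_\eta u_t(0)\le\partial_\eta g(0)$.
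\end{lemma}

\begin{proof}
The Poisson inequality in the half-disc gives
$$\partial_\eta u_t(0)\le\frac2{\pi\delta}\int_0^\pi u_t(\delta e^{i\tau})\sin\tau\,d\tau ,$$
and equality holds for $g$. Apply Fatou's lemma.
\end{proof}

\subsection{The lower bound}
Take $\delta$ so small that $w<\frac12$ and $|\phi|<1$ on the half-disc. Since $\|X-X^\flat\|\le2/y$, Proposition \ref{extremal} gives
$$\limsup\Lambda^{-1}\log\|X\|\le\max(\phi-w,-2)=\phi-w$$
on the open semicircle. Let $\varepsilon>0$, and let $\Pi$ be the spectral projection onto $\{N_n\le(\mu(x)-\varepsilon)\sqrt{t\Lambda}\}$. We claim that
\begin{equation}\label{lower}
\|\Pi\psi_t\|\to0 .
\end{equation}
Otherwise $\|\Pi\psi_t\|$ is bounded below along a subsequence. The projection $\Pi$ acts on the sites $m>n$, so $\Pi X=\ell_n\Pi\psi_t$. Hence
$$u_t=\Lambda^{-1}\log\big(\|\Pi X\|/\|\Pi\psi_t\|\big)$$
is nonpositive for $\Im z\ge0$, and Lemma \ref{hopf} applies with $g=\phi-w$. By \eqref{der}, $\limsup\partial_\eta u_t(0)\le-x-\mu(x)$. On the other hand, \eqref{sym} and \eqref{count} give
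$$\partial_\eta u_t(0)=-\frac{\langle\Pi\psi_t,(n+N_n)\Pi\psi_t\rangle}{\sqrt{t\Lambda}\,\|\Pi\psi_t\|^2}\ge-x-\mu(x)+\varepsilon+o(1).$$
This contradiction proves \eqref{lower}.

\subsection{The upper bound}
Consider the scalar function $f(z)=\langle\beta\otimes\psi_t,Y(z)\rangle$. It satisfies $|f|\le1$ on the real axis and $f(0)=1$. By \eqref{sym} and \eqref{count},
$$\partial_\eta\big(\Lambda^{-1}\log|f|\big)(0)=\E_tN_n/\sqrt{t\Lambda}.$$
If $b$ is an entry of $\ell_n(\zeta)$ or $r_n(\zeta)$, Lemma \ref{comm} gives $\|b^*\psi_t\|^2\le\|b\psi_t\|^2+2/y$. So Proposition \ref{apriori} with $\xi=\beta\otimes\psi_t$ yields, for $z\in\C_+$ and large $t$,
$$|f|\le C\sqrt{y\log y}\,\Big[\|X^\flat\|+y^{-1/2}+|e^\theta|\big(\|Z\|+y^{-1/2}\big)\Big].$$
Here we have used the sharper value of $B$ in the antiparallel case. It follows that $v_4=v[e^{-\theta/2}f]$ satisfies
$$v_4\le\max(1+v_1,\,1+v_2,\,|\phi|)\le1+|\phi| .$$
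By Proposition \ref{extremal}, $v_4\le\frac12=w$ on $\Gamma_3$. By \eqref{N1}, the upper limit of $v_4$ at each real point is at most $0$. The function $v_4-w$ is subharmonic and bounded above in $\C_+\setminus\overline{\Gamma_3}$, so the extended maximum principle gives $v_4\le w$ there. We apply Lemma \ref{hopf} with $g=w+\phi$ to the functions $\Lambda^{-1}\log|f|$, which are uniformly bounded above by \eqref{N1}. This gives
\begin{equation}\label{upper}
\limsup\ \E_tN_n/\sqrt{t\Lambda}\le\mu(x).
\end{equation}

Since $N_n\ge0$, \eqref{lower} and \eqref{upper} imply $\E_t|N_n/\sqrt{t\Lambda}-\mu(x)|\to0$. This proves the theorem in every range $|n|\le M\sqrt{t\Lambda}$, because
$$\sqrt{t\Lambda}\,\mu\big(n/\sqrt{t\Lambda}\big)=\tfrac12\Big(\sqrt{n^2+\tfrac2\pi t\log t}-n\Big).$$
Finally, $N_n$ is nonnegative and nonincreasing in $n$. The dynamics preserves the difference between the numbers of particles on the two half-chains. So in the state $\psi_t$ the quantity $N_n+n$ is the number of down spins at sites $m\le n$, which is nonnegative and nondecreasing. Since $\mu(M)=\mu(-M)-M$ tends to $0$ as $M\to\infty$, the convergence is uniform in $n\in\mathbb Z$.\qed

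\section{Appendix: Algebraic properties of the Jost solutions}

\begin{proof}[Proof of Lemma \ref{inter}]
Let $\adj M=\operatorname{tr}M-M$ be the adjugate with respect to the auxiliary spin, so that $\adj P_m=1-P_m$. If the entries involved commute, then $\widetilde{M\ell}=\tilde\ell\adj M$ and $\widetilde{rM}=(\adj M)\tilde r$. Also
$$\adj R_m(\zeta-1)=\frac{\zeta-P_m}{\zeta}=\Big(1-\frac1\zeta\Big)R_m(\zeta)^{-1}.$$
From $\ell_m=R_m\ell_{m-1}$ and $r_{m-1}=r_mR_m$ we therefore get
$$\tilde\ell_m(\zeta-1)R_m(\zeta)=\Big(1-\frac1\zeta\Big)\tilde\ell_{m-1}(\zeta-1),\quad R_m(\zeta)\tilde r_{m-1}(\zeta-1)=\Big(1-\frac1\zeta\Big)\tilde r_m(\zeta-1).$$
This reduces the lemma to $n=0$. For $n=0$, the identities for $r$ and $\tilde r$ follow from those for $\ell$ and $\tilde\ell$, which we prove for all real $t$, by reflecting and taking adjoints.

The relations between transpositions give $[P_{m-1,m},(\zeta+P_m)(\zeta+P_{m-1})]=P_m-P_{m-1}$. This is Sutherland's identity
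$$[1-P_{m-1,m},R_mR_{m-1}]=R_m'R_{m-1}-R_mR_{m-1}',\qquad R_m'=\frac{1-P_m}{(\zeta+1)^2}.$$
So in the commutator of $H$ with $R_0\cdots R_{-L}$ the interior bonds give a telescoping sum. On $\alpha\otimes\psi$, with $\psi$ local and $L$ large, the terms at the left end vanish because all the spins involved are in the state $\alpha$. With $h=1-P_{0,1}$ we obtain, on local vectors,
\begin{equation}\label{tel}
\ell_0H-H\ell_0=([R_0,h]-R_0')\ell_{-1}=\frac1{\zeta+1}\Big([P_0,h]-\frac{1-P_0}{\zeta+1}\Big)\ell_{-1}.
\end{equation}
Since $P_0P_{0,1}P_0=P_1$, we have
$$V(\zeta)=R_0hR_0^{-1}-h-\frac{1-P_0}{\zeta^2-1}.$$
Thus \eqref{tel} says that $\ell_0H=(H+V)\ell_0$.

Next replace $\zeta$ by $\zeta-1$ in \eqref{tel} and apply the tilde. With $\tilde\ell_m=\tilde\ell_m(\zeta-1)$ this gives
$$\tilde\ell_0H-H\tilde\ell_0=\frac1\zeta\,\tilde\ell_{-1}\Big(-[P_0,h]-\frac{P_0}\zeta\Big).$$
We have $(\zeta-P_0)V(\zeta)=[P_0,h]-\frac{1-P_0}{\zeta-1}$. So the last parenthesis equals $(\zeta-P_0)(\epsilon-V(\zeta))$, where $\epsilon=-\frac1{\zeta(\zeta-1)}$. Hence $\tilde\ell_0(H+V(\zeta))=(H+\epsilon)\tilde\ell_0$.

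The operators $\ell_0$, $\tilde\ell_0$ and $V$ are bounded, and the local vectors form a core for $H$. So both relations extend to the domain of $H$ and can be exponentiated.
\end{proof}

\begin{proof}[Proof of Lemma \ref{comm}]
Entries of $\ell_n$ and of $r_n$ act on disjoint sets of sites, so we may assume that $b,b'$ come from the same operator. By strong convergence it suffices to consider matrix elements, between unit vectors of $\C^2$, of a finite product $\mathcal T=R_LR_{L-1}\cdots R_{L'}$. Take two auxiliary spins, with exchange operator $P$ and corresponding products $\mathcal T_1,\mathcal T_2$. The Yang--Baxter equation \cite{Fa} gives
$$(\zeta-\zeta'+P)\,\mathcal T_1(\zeta)\mathcal T_2(\zeta')=\mathcal T_2(\zeta')\mathcal T_1(\zeta)\,(\zeta-\zeta'+P).$$
Since the $\mathcal T_j$ are contractions, $\|[\mathcal T_1(\zeta),\mathcal T_2(\zeta')]\|\le2/|\zeta-\zeta'|$. For $\Re\zeta'=0$ the operator $\mathcal T_2(\zeta')$ is unitary, and therefore
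$$\|[\mathcal T_1(\zeta),\mathcal T_2(\zeta')^*]\|\le2/y .$$
This commutator is bounded and antiholomorphic in $\Re\zeta'\ge0$, so the bound holds in the whole half-plane. Its matrix elements in the two auxiliary spins are the commutators in the statement.
\end{proof}

\end{document}
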